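\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Blow-up without symmetry for the Zakharov system in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study finite energy solutions of the Zakharov system in $\R^2$ whose mass is less than $\frac74$ of the ground state mass. An explicit inequality between energy, momentum and mass forces blow-up in finite time, with no assumption of symmetry, decay or closeness to a special solution. In the same mass range, every finite time blow-up is stable, concentrates at a fixed point and has an at most polynomial rate, and solutions of negative energy cannot blow up in infinite time. The proof centers Merle's virial identity at the moving core of the solution. An ergodic argument on Cherenkov radiation shows that the core cannot drift faster than sound.
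\end{abstract}
\maketitle

\section{Introduction}
The subject of this paper is the scalar Zakharov system in Hamiltonian form,
\begin{equation}\label{Z}
\begin{cases}
i\partial_tu+\Delta u=nu,\\
\partial_tn+\dv v=0,\\
\partial_tv+\nabla(n+|u|^2)=0,
\end{cases}
\end{equation}
on $\R^2$, with data in the energy space $\mathcal H=\{(u,n,v)\in H^1\times L^2\times L^2:\operatorname{curl}v=0\}$. The complex function $u$ is the envelope of the electric field in a plasma. The real quantities $n$ and $v$ are the density fluctuation and the velocity of the ions. Zakharov \cite{Z} derived the model in order to predict that Langmuir waves collapse. The mass, energy and momentum
\[
M=\int|u|^2,\qquad H=\int|\nabla u|^2+n|u|^2+\tfrac12(n^2+|v|^2),\qquad P=\int\Im(\bar u\nabla u)+nv
\]
are conserved. We write $M_Q=\norm{Q}_{L^2}^2$, where $Q$ is the positive radial $H^1$ solution of $\Delta Q-Q+Q^3=0$.

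Our goal is to deduce collapse from the values of these quantities alone, as Glassey \cite{Gl} did for the nonlinear Schr\"odinger equation with finite variance. A solution with maximal interval $(-T_-,T_+)$ \emph{blows up} forward in time if $T_+<\infty$. It \emph{grows up} if $T_+=\infty$ and it is unbounded in $\mathcal H$ on $[0,\infty)$.

\subsection{Known well-posedness results.}
The local theory in $\mathcal H$ is due to Bourgain and Colliander \cite{BC}, see also \cite{GTV,MN}. Bejenaru, Herr, Holmer and Tataru \cite{BHHT} reached $(u,n)\in L^2\times H^{-1/2}$, and Sanwal \cite{S} enlarged the admissible set of Sobolev indices. Grube \cite{Gr} proved norm inflation on most of the complement of that set. Inside the well-posed set small data stay small for a fixed time, and the question becomes which large data lead to a breakdown. Glangetas and Merle \cite{GM} showed that solutions in $\mathcal H$ with $M\le M_Q$ are global.

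\subsection{Known blow-up results.}
Radial self-similar blow-up solutions with masses arbitrarily close to $M_Q$ were constructed in \cite{GM}. The same work shows that every blow-up solution concentrates the mass $M_Q$ near some moving point. Merle proved the lower bound $\norm{\nabla u(t)}_{L^2}\gtrsim(T_+-t)^{-1}$ in \cite{M2}. In \cite{M1} he found a virial identity, and deduced that radial solutions of negative energy blow up or grow up. Liu \cite{Liu} recently removed the second alternative for radial data in $H^2\times H^1\times H^1$, in two and three dimensions. For constructions of blow-up solutions in dimensions three and four we refer to \cite{Y,KS}.

The results on finite time blow-up without symmetry that we know from the literature are perturbative. The closest one is by Ghoul, Liu and Masmoudi \cite{GLM}. They prove that the self-similar solutions of \cite{GM} with small parameter, whose mass is close to $M_Q$, are asymptotically stable in the energy space.

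\subsection{New results.}
We treat all solutions in an explicit range of masses, in which the solution need not resemble $Q$.

\begin{theorem}[Blow-up criterion]\label{T1}
Let $(u,n,v)$ be a solution in $\mathcal H$ with $M<\frac74M_Q$ and $H<0$.
\begin{enumerate}
\item[(a)] The solution blows up in finite time, in both time directions, if
\begin{equation}\label{kappa}
\kappa:=2H+|P|+\tfrac18(M-M_Q)<0.
\end{equation}
\item[(b)] Whatever the sign of $\kappa$, the solution does not grow up.
\item[(c)] If the data are invariant under one nontrivial rotation, the solution blows up in finite time in both directions.
\end{enumerate}
\end{theorem}

\begin{theorem}[Stability, location and rate]\label{T2}
Let $(u,n,v)$ be a solution in $\mathcal H$ with $M<\frac74M_Q$, of any energy, and suppose that $T=T_+<\infty$.
\begin{enumerate}
\item[(a)] All solutions with nearby data in $\mathcal H$ blow up, and $T_+$ is continuous at the given data.
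\item[(b)] There is a point $x_*\in\R^2$ such that
\[
\lim_{A\to\infty}\liminf_{t\uparrow T}\int_{|x-x_*|\le A(T-t)}|u(t,x)|^2\,dx\ge M_Q .
\]
\item[(c)] There are $q=q(M)$ and $C$ such that, for $0\le t<T$,
\[
\norm{(u,n,v)(t)}_{\mathcal H}\le\frac{C}{(T-t)^{q}},\qquad\int_0^t\norm{v(s)}_{L^2}^2\,ds\le\frac C{T-t}.
\]
\end{enumerate}
\end{theorem}

\begin{rem}
Let $f\in H^1$ be any function with $\norm f_{L^2}^2<\frac74M_Q$ and $\norm{\nabla f}_{L^2}^2<\frac12\norm f_{L^4}^4$. The data $u_0=kf(k\,\cdot)$, $n_0=-|u_0|^2$, $v_0=0$ satisfy \eqref{kappa} for all large $k$. Theorem \ref{T2}(a) applies to every solution from \cite{GM,Liu} in our mass range. Its analogue for the cubic Schr\"odinger equation is false \cite{MRS}.
\end{rem}

\begin{rem}
We fall short of the expected statement that $H<0$ always forces blow-up. Apart from Remark \ref{kfold}, masses $M\ge\frac74M_Q$ are not treated. For $H<0\le\kappa$ we do not exclude bounded solutions with a moving core. We also do not prove that $q=1$.
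\end{rem}

Here is the idea. A solution of negative energy has a core which carries essentially the mass $M_Q$. Without symmetry the virial weight has to follow the center $X(t)$ of this core. This produces an error $\dot X\cdot\Pi$, where $\Pi$ is the momentum outside the core, and the error has the same size as the terms with a good sign. If the mass outside the core is below $\frac34M_Q$, the good terms dominate for speeds $|\dot X|$ up to slightly more than $1$, the speed of sound. This is the origin of $\frac74=1+\frac34$.

We have no such bound for the instantaneous speed, since $u$ propagates arbitrarily fast. The main new step, Proposition \ref{drift}, bounds the average speed: a nonnegative density whose core drifts supersonically would radiate more sound than the energy allows.

\subsection{Outline}
Section \ref{S2} collects notation and the balance laws. In Section \ref{S3} we construct the center of the core and bound its drift. We then derive a virial inequality at every scale, and from it an a priori bound which yields both theorems. The appendix contains two localized Gagliardo--Nirenberg inequalities.

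\section{Notation and preliminaries}\label{S2}
We write $\norm\cdot$ for the norm of $L^2(\R^2)$ and $\rho=|u|^2$. For a real symmetric matrix $B$ we put $B(y,z)=\Re(By\cdot\bar z)$. We fix a small $\gamma>0$ with
\[
M<(\tfrac74-3\gamma)M_Q .
\]
The constants $c,C$ and those implicit in $\lesssim$ and $\simeq$ may depend on $\gamma$. The letter $C_0$ denotes absolute constants. Weinstein's inequality \cite{W} reads
\begin{equation}\label{GN}
\int|f|^4\le\frac{2}{M_Q}\norm f^2\norm{\nabla f}^2 .
\end{equation}

\subsection{Local theory and balance laws}
We use the following facts from \cite{BC,GTV,MN}. Data in $\mathcal H$ have a unique maximal solution in $C((-T_-,T_+);\mathcal H)$. The time $T_+$ is lower semicontinuous in the data. On compact subintervals the solution depends continuously on the data and is a limit of smooth solutions. If $T_+<\infty$, then the $\mathcal H$ norm tends to infinity as $t\uparrow T_+$. (These papers work with $\partial_tn\in H^{-1}$. The low frequencies of $v$ are recovered by integrating the third equation.) The symmetry $(u,n,v)(t)\mapsto(\bar u,n,-v)(-t)$ reduces everything to forward time.

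The energy can be written as
\begin{equation}\label{energy}
2H=2\norm{\nabla u}^2-\norm\rho^2+\norm{n+\rho}^2+\norm v^2 .
\end{equation}
The momentum density $p=\Im(\bar u\nabla u)+nv$ satisfies
\begin{equation}\label{mom}
\partial_tp+\dv\Theta=\tfrac12\nabla\Delta\rho,\qquad
\Theta=2\Re(\nabla\bar u\otimes\nabla u)+v\otimes v+\big(\tfrac12n^2+n\rho-\tfrac12|v|^2\big)I ,
\end{equation}
and $\int\tr\Theta=2H-\norm v^2$. This is the local form of the virial identity of \cite{M1}. For smooth solutions it is a direct computation using $\operatorname{curl}v=0$. It extends to $\mathcal H$ by approximation, since $p$ and $\Theta$ converge in $C_tL^1_x$.

For a measure $\mu$ on $\R\times\R^2$, let $\mu^{J}$ be its restriction to $J\times\R^2$. For $\omega\in S^1$, let $\mu_\omega$ be its image under $(t,x)\mapsto t-x\cdot\omega$. For finite $\mu$, polar coordinates give
\begin{equation}\label{Rdef}
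\mathcal R(\mu):=\int_{S^1}\int_\R|k|^3|\widehat{\mu_\omega}(k)|^2\,dk\,d\omega
=2\int_{\R^2}|\xi|^2\Big|\int e^{i(t|\xi|-x\cdot\xi)}d\mu\Big|^2d\xi .
\end{equation}
This is the sound energy radiated by the source $\mu$, up to a constant. Indeed, $W=n+i|\nabla|^{-1}\partial_tn$ solves $i\partial_tW=|\nabla|(W+\rho)$, and $\norm W^2=\norm n^2+\norm v^2$. Duhamel's formula therefore gives, for $\mu=\rho\,dx\,dt$,
\begin{equation}\label{rad}
\mathcal R(\mu^{[t_1,t_2]})\lesssim\norm{W(t_1)}^2+\norm{W(t_2)}^2 .
\end{equation}

\section{Blow-up}\label{S3}
We call a state \emph{concentrated} if $u\ne0$ and $H\le\varepsilon_0\norm\rho^2$, where $\varepsilon_0=\varepsilon_0(\gamma)>0$ is fixed in the next lemma. States of negative energy are concentrated. By \eqref{energy}, so are all states of a solution close to its blow-up time. The mass concentration in the next lemma goes back to \cite{GM}. We also need that more than half of $\norm n^2$ sits in the same ball.

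\begin{lemma}[The core]\label{core}
If $\varepsilon_0$ is small, every concentrated state satisfies
\begin{equation}\label{sizes}
\norm v\lesssim\norm n\simeq\norm\rho\simeq\norm{\nabla u}.
\end{equation}
Moreover, there are a ball $D$ of radius $\simeq\norm n^{-1}$ and a real function $f$ supported in $D$ with
\[
\int_D\rho\ge(1-\gamma)M_Q,\qquad\norm f\le1,\qquad\norm{\nabla f}\lesssim\norm n,\qquad-\int nf\ge\tfrac34\norm n .
\]
\end{lemma}

\begin{proof}
By \eqref{GN} and \eqref{energy},
\[
\tfrac47\norm\rho^2\le2\norm{\nabla u}^2\le(1+2\varepsilon_0)\norm\rho^2,\qquad\norm{n+\rho}^2+\norm v^2\le(\tfrac37+2\varepsilon_0)\norm\rho^2 .
\]
This gives \eqref{sizes}. The remaining claims are invariant under $(u,n,v)\mapsto(ku,k^2n,k^2v)(k\,\cdot)$, so we assume $\norm n=1$. Let $\varepsilon\ll\gamma$ and $\varepsilon_0\le\varepsilon$. For $L=L(\varepsilon)$ large, Lemma \ref{locGN}(a) provides a ball $B(x_0,L)$ with mass at least $(1-\gamma)M_Q$.

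Among the first $\lceil1/\varepsilon\rceil$ dyadic annuli around this ball, choose one on which $\int n^2\le\varepsilon$. Take smooth cutoffs with $\chi_1^2+\chi_2^2=1$, where $\chi_1=1$ on the inner side of the annulus and $\chi_2=1$ on the outer side. Put
\[
u_i=\chi_iu,\qquad m_i=\norm{u_i}^2/M_Q,\qquad a_i=\norm{|u_i|^2},\qquad q_i=-a_i^{-1}\int n|u_i|^2,
\]
with $q_i=0$ if $u_i=0$. Then $m_1+m_2\le\frac74$, $m_2\le\frac34$ and $q_1^2+q_2^2\le1+\varepsilon$. For large $L$,
\[
\tfrac12+\sum_{i=1,2}\big(\norm{\nabla u_i}^2-q_ia_i\big)\le H+C_0L^{-2}\le C_0\varepsilon .
\]
By \eqref{GN}, the $i$-th summand is at least $-\frac12m_iq_i^2$. Using this only for $i=2$ gives $q_1a_1\ge\frac18-C_0\varepsilon$. Hence $q_1>0$ and $a_1\ge\frac1{10}$. Using it for both $i$ gives $1-C_0\varepsilon\le m_1q_1^2+m_2(1-q_1^2)$, so that
\[
q_1^2\ge\frac{1-m_2-C_0\varepsilon}{\frac74-2m_2}\ge\tfrac47-C_0\varepsilon .
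\]
Let $f$ be the mollification of $|u_1|^2/a_1$ at scale $\varepsilon$. Since
\[
\norm{|u_1|^2}_{\dot H^{1/2}}\le C_0\norm{\nabla|u_1|^2}_{L^{4/3}}\le C_0,
\]
the mollification changes this function by at most $C_0\varepsilon^{1/2}$ in $L^2$. As $\frac47>(\frac34)^2$, the lemma follows for small $\varepsilon$.
\end{proof}

The core can only move or shrink by moving the ions.

\begin{lemma}[Center and scale]\label{center}
Suppose that a solution is concentrated at all times of an interval $I$. There are $A=A(\gamma)$ and Lipschitz functions $X:I\to\R^2$, $\lambda:I\to(0,\infty)$ with
\begin{equation}\label{X}
\lambda\simeq\norm n^{-1},\qquad|\dot X|+|\dot\lambda|\lesssim\lambda\norm v\lesssim1,\qquad\int_{|x-X|\le A\lambda}\rho\ge(1-\gamma)M_Q .
\end{equation}
\end{lemma}

\begin{proof}
Let $D_t$ and $f_t$ be given by Lemma \ref{core}. Fix $t_0\in I$ and put $\sigma(t)=\int_{t_0}^t\norm v$. Suppose that $|\sigma(t)-\sigma(s)|\le c$, and name the two times so that $\norm{n(s)}\ge\norm{n(t)}$. For small $c$, the second equation of \eqref{Z} gives
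\[
\Big|\int(n(t)-n(s))f_s\Big|\le c\norm{\nabla f_s}\le0.01\norm{n(s)} .
\]
Thus $-\int n(t)f_s\ge0.74\norm{n(s)}$, and in particular $\norm{n(t)}\ge0.74\norm{n(s)}$. If $D_s$ and $D_t$ were disjoint, Bessel's inequality would give $\norm{n(t)}^2\ge(0.74^2+0.75^2)\norm{n(t)}^2$, which is false. So the two balls meet and have comparable radii.

Choose times $t_j$ with $\sigma(t_j)=jc$, for all integers $j$ for which this is possible. Let $X(t_j)$ be the center of $D_{t_j}$, and let $\lambda(t_j)=\norm{n(t_j)}^{-1}$. Interpolate affinely in $\sigma$, and extend by constants beyond a first or last $t_j$. Then \eqref{X} holds.
\end{proof}

We come to the main step. The mechanism is Cherenkov radiation, as in models of Hamiltonian friction \cite{FG}. Bounds on the speed of a spatial center also appear in the study of wave equations, for instance in \cite{KV}. There they rest on finite speed of propagation, which \eqref{Z} lacks.

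\begin{proposition}[No supersonic drift]\label{drift}
For every $\delta'>0$ there is $L=L(\delta',\gamma)$ with the following property. In the setting of Lemma \ref{center}, if $J=[t,t+Lr]\subset I$ and $\lambda\le r$ on $J$, then
\[
|X(t+Lr)-X(t)|\le(1+\delta')|J|+\delta'r^2\int_J\norm v^2 .
\]
\end{proposition}

\begin{proof}
We use only \eqref{X}, the bound on the mass, and the estimate
\begin{equation}\label{rad2}
\mathcal R(\mu^{[t_1,t_2]})\lesssim\lambda(t_1)^{-2}+\lambda(t_2)^{-2},
\end{equation}
which follows from \eqref{rad} and \eqref{sizes}. These properties and the claim are invariant under $(\rho,v)\mapsto r^2(\rho,v)(rt,rx)$ and $(X,\lambda)\mapsto r^{-1}(X,\lambda)(rt)$. So we may take $r=1$.

If the claim is false, there are counterexamples on intervals $[0,L_j]$ with $L_j\to\infty$. Since the curves $X_j$ are uniformly Lipschitz, they satisfy
\begin{equation}\label{counter}
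|X_j(L_j)-X_j(0)|\ge(1+\delta')L_j,\qquad\int_0^{L_j}\norm{v_j}^2\lesssim L_j/\delta' .
\end{equation}

\emph{Step 1: a stationary limit.}
Let $\mathcal K$ be the set of triples $z=(\mu,X,\lambda)$ of the following kind. The measure $\mu\ge0$ on $\R\times\R^2$ satisfies $\mu(J\times\R^2)\le2M_Q|J|$ for all intervals $J$. The functions $X:\R\to\R^2$ and $\lambda:\R\to[0,1]$ have the Lipschitz constant from \eqref{X}, and $X(0)=0$. With vague and locally uniform convergence, $\mathcal K$ is a compact metrizable space. Moving the origin to $(t,X(t))$ defines a continuous flow $\theta_t$ on $\mathcal K$.

The counterexamples give points $z_j\in\mathcal K$, if we extend $\mu_j$ by zero and $X_j,\lambda_j$ by constants. Average the Dirac masses at $\theta_tz_j$ over $\sqrt{L_j}\le t\le L_j-\sqrt{L_j}$. A subsequence of these averages converges to an invariant probability measure $\PP$. By \eqref{counter}, the mean of $X(1)$ under $\PP$ has length at least $1+\delta'$.

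Every point in the support of $\PP$ is a limit of points $\theta_{t_j}z_j$ with $t_j$ in the above range. Such a limit satisfies \eqref{rad2} whenever $\lambda(t_1),\lambda(t_2)>0$. To see this, test the last expression in \eqref{Rdef} against functions in $C_c^\infty(\R^2\setminus\{0\})$. The limit also satisfies
\begin{equation}\label{tube}
\mu\{(t,x):t\in J,\ |x-X(t)|\le A+1\}\ge\tfrac12M_Q|J|\quad\text{for all intervals }J .
\end{equation}
By \eqref{X} and \eqref{counter}, the set where $\max_{[0,1]}\lambda<\varepsilon$ contributes $O_{\delta'}(\varepsilon)$ to the average of $|X(1)|$, uniformly in $j$. Hence $X(1)=0$ almost surely on the event $\{\lambda\equiv0\}$.

We replace $\PP$ by a suitable ergodic component. It has the same properties, except that the mean $w$ of $X(1)$ now only satisfies $|w|>1$. In particular, the invariant event $\{\lambda\equiv0\}$ is null. We fix a point $z$ in the support of $\PP$ at which Birkhoff's theorem holds for all continuous functions, and for the countably many functions used in Step 3. Then $X(t)/t\to w$. After a shift in time, there are $\lambda_1>0$ and $D_j\to\infty$ with $\lambda(0),\lambda(D_j)\ge\lambda_1$. Therefore
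\begin{equation}\label{rad3}
\sup_j\mathcal R(\mu^{[0,D_j]})<\infty .
\end{equation}
In the rest of this proof, constants may depend on $\PP$ and $z$.

\emph{Step 2: the mass near null planes.}
Fix an even function $0\le\psi\in C_c^\infty(-1,1)$ with integral one. We claim that for almost every $\omega$,
\begin{equation}\label{slab}
\norm{\mu_\omega*\psi}_{L^\infty}\le\frac{2M_Q}{|1-w\cdot\omega|}.
\end{equation}
Let $F_j=(\mu^{[0,D_j]})_\omega*\psi$. By \eqref{rad3} and Fatou's lemma, for almost every $\omega$ there is a subsequence along which $F_j$ is bounded in $\dot H^{3/2}(\R)$. Also $|\widehat{F_j}|\lesssim D_j$. Splitting at frequency $D_j^{-1/2}$, we find $\int|F_j'|^2=O(D_j^{1/2})$. Hence $\int|F_j'|=O(D_j^{3/4})$ on every interval of length $O(D_j)$.

Suppose that $(\mu_\omega*\psi)(s_0)>h>0$. Choose $g\in C_c(\R\times\R^2)$ with $0\le g\le\psi(s_0-t+x\cdot\omega)$ and $\int g\,d\mu>h$. The last inequality defines an open neighborhood $U$ of $z$, so $\PP(U)>0$. Put $s(t)=s_0+t-X(t)\cdot\omega$. If $\theta_tz\in U$, and $t\in[0,D_j]$ is at least a fixed distance from the endpoints, then $F_j(s(t))>h$.

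Let $\varepsilon>0$. By ergodicity, the open set $\bigcup_{|t|\le\ell}\theta_tU$ has measure greater than $1-\varepsilon$ for some $\ell$. So for large $j$, all times in $[0,D_j]$ outside a set of measure $2\varepsilon D_j$ are within $\ell$ of a time $t$ with $F_j(s(t))>h$. The map $s$ is Lipschitz, and the interval $s([0,D_j])$ has length at least $(|1-w\cdot\omega|-o(1))D_j$. Outside a subset of measure $C\varepsilon D_j$, its points $\sigma$ therefore satisfy
\[
F_j(\sigma)\ge h-\int_{\sigma-C\ell}^{\sigma+C\ell}|F_j'| .
\]
We integrate over these $\sigma$ and use $F_j\ge0$. This gives
\[
2M_QD_j\ge h\big(|1-w\cdot\omega|-C\varepsilon-o(1)\big)D_j-O(\ell D_j^{3/4}).
\]
Letting $j\to\infty$ and then $\varepsilon\to0$ proves \eqref{slab}.

\emph{Step 3: most of the mass is spacelike separated.}
Let $\eta>0$ be small. Call a time $t$ good if
\[
|X(t+\tau)-X(t)-w\tau|\le\tfrac12(|w|-1)|\tau|\quad\text{for all }|\tau|\ge L_0 .
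\]
Almost surely $X(\tau)/\tau\to w$ as $\tau\to\pm\infty$. So for a large integer $L_0$, the time $0$ is good with probability at least $1-\eta$. For a large integer $r_0\ge A+1$, the mean of $\mu([0,1]\times\{|x|>r_0\})$ is at most $\eta$.

Let $D=D_j$ be large, and let $\nu$ be the restriction of $\mu$ to
\[
\{(t,x):t\in[0,D]\text{ good},\ |x-X(t)|\le r_0+\operatorname{Lip}X\}.
\]
By Birkhoff's theorem, the good times in $[0,D]$ have measure at least $(1-2\eta)D$, and $\nu'=\mu^{[0,D]}-\nu$ has total mass at most $C\eta D$. There is $L_1=L_1(\eta)$ such that any two points of the above set with $|t-t'|\ge L_1$ satisfy
\begin{equation}\label{space}
(1+c)|t-t'|\le|x-x'|\le C|t-t'| .
\end{equation}
Here and below, $c$ and $C$ do not depend on $\eta$ or $D$.

\emph{Step 4: such a source radiates too much.}
Put $\psi_a=a^{-1}\psi(\cdot/a)$, $\ell=D^{1/3}$ and $\varphi=\psi_1-\psi_\ell$. For a finite measure $\alpha$ define
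\[
E(\alpha)=\int_{S^1}\int(\nu_\omega*\varphi)\,d\alpha_\omega\,d\omega
=\iint(K_1-K_\ell)(t-t',x-x')\,d\nu\,d\alpha,
\]
where
\[
K_a(t,x)=\int_{S^1}\psi_a(t-x\cdot\omega)\,d\omega=2\int_{|\sigma|<|x|}\frac{\psi_a(t-\sigma)}{\sqrt{|x|^2-\sigma^2}}\,d\sigma .
\]
We always have $0\le K_a\le C/a$. If $(1+c)|t|\le|x|\le C|t|$ and $|t|/a$ is large, then
\[
K_a(t,x)=2(|x|^2-t^2)^{-1/2}+O(a/t^2).
\]
After enlarging $L_1$, \eqref{space} gives three bounds on the kernel of $E(\nu)$, where $\tau=|t-t'|$:
\begin{itemize}
\item $K_1\ge c/\tau$ for $L_1\le\tau\le\ell$;
\item $K_\ell\le C/\ell$ for $\tau\le C\ell$;
\item $|K_1-K_\ell|\le C\ell/\tau^2$ for $\tau\ge C\ell$.
\end{itemize}
The last two contribute $O(D)$. For each $\tau\le\ell$, the times $t$ for which $t$ and $t+\tau$ are good times in $[0,D]$ have measure at least $D/2$. With \eqref{tube} we obtain
\begin{equation}\label{E1}
E(\nu)\ge cD\log D-C_\eta D .
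\end{equation}

By \eqref{slab} and $\nu\le\mu$, the measure $\nu_\omega$ gives every unit interval a mass of at most
\[
m(\omega)=C\min\{D,|1-w\cdot\omega|^{-1}\}.
\]
Since $|w|>1$, the zeros of $1-w\cdot\omega$ on $S^1$ are simple, and $\int m\,d\omega\le C\log D$. As $\norm{\nu_\omega*\varphi}_{L^\infty}\le Cm(\omega)$, it follows that
\begin{equation}\label{E2}
|E(\nu')|\le C\eta D\log D .
\end{equation}

Finally, $\psi$ is even, so $|\hat\varphi(k)|\le C\min\{1,k^2\ell^2\}$. Hence $|\hat\varphi(k)|^2|k|^{-3}\le C\ell^3(1+k^2)^{-1}$. Moreover,
\[
\int\frac{|\widehat{\nu_\omega}(k)|^2}{1+k^2}\,dk=\pi\iint e^{-|s-s'|}\,d\nu_\omega\,d\nu_\omega\le CDm(\omega).
\]
Plancherel's theorem, the Cauchy--Schwarz inequality and \eqref{rad3} now give
\begin{equation}\label{E3}
|E(\mu^{[0,D]})|\le C(\ell^3D\log D)^{1/2}=CD\sqrt{\log D}.
\end{equation}
Since $E(\nu)=E(\mu^{[0,D]})-E(\nu')$, the estimates \eqref{E1}--\eqref{E3} contradict each other if $\eta$ is small and $D\to\infty$.
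\end{proof}

We now set up the virial argument. From here on we are in the setting of Lemma \ref{center} with $\lambda\le\lambda_0$ on $I$, and constants may also depend on $\lambda_0$. Absorbing the potential energy by the defect of a truncated weight is the method of Ogawa and Tsutsumi \cite{OT}. For recent radial versions see \cite{Liu,ND}.

Fix $0<\delta\ll\gamma$. Choose a smooth function $\beta:[0,\infty)\to[0,2]$ with $\beta=2$ near $0$ and $\beta=0$ on $[1,\infty)$, and put
\[
b(r)=\exp\Big(-\int_r^\infty\beta(s)\,\frac{ds}s\Big).
\]
We arrange that at every point
\begin{equation}\label{either}
\beta\le\delta\quad\text{or}\quad b\le\delta .
\end{equation}
For this it suffices to keep $\beta\le\delta$ on an interval $[r_1,1]$ with $\int_{r_1}^1\beta\,ds/s\ge\log(1/\delta)$. The function $b$ is nondecreasing, it is a multiple of $r^2$ near $0$, and $b\simeq\min\{1,r^2\}$.

For $R>0$ we write $y=x-X(t)$ and evaluate $b$ and $\beta$ at $|y|/R$. Define
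\[
a(y)=(1-b)y,\qquad B=I-\nabla a .
\]
The field $a$ is smooth and supported in $|y|\le R$. The matrix $B$ is symmetric, with radial eigenvalue $b(1+\beta)$ and angular eigenvalue $b$. We put
\[
V=\int a\cdot p,\qquad\Pi=\int Bp,\qquad G_R=\norm v^2+\int b\,(n^2+|\nabla u|^2).
\]
The quantity $G_R$ is nonincreasing in $R$, and $G_R\lesssim\norm n^2$. Since $|a|\lesssim Rb^{1/2}$, we have
\begin{equation}\label{V}
|V|\lesssim R(G_R+1).
\end{equation}
By \eqref{mom}, for almost every $t$,
\begin{equation}\label{dV}
\dot V=2H-\Big(\norm v^2+\int B:\Theta\Big)+\dot X\cdot(\Pi-P)+O(R^{-2}).
\end{equation}

\begin{lemma}[Coercivity up to the speed of sound]\label{coer}
There is $c_1>0$ such that, for all $R>0$ and all $\zeta\in\R^2$ with $|\zeta|\le1+\delta$,
\[
\norm v^2+\int B:\Theta-\zeta\cdot\Pi\ge c_1G_R-\tfrac18|\zeta|^2(M-M_Q)-C_0\gamma-CR^{-2}.
\]
\end{lemma}

\begin{proof}
Let $\tilde u=e^{-i\zeta\cdot x/4}u$. Then
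\[
2B(\nabla u,\nabla u)-B(\zeta,\Im(\bar u\nabla u))=2B(\nabla\tilde u,\nabla\tilde u)-\tfrac18B(\zeta,\zeta)\rho .
\]
By \eqref{either}, $B\le1+\delta$. On $|y|\le A\lambda$ we have $B\lesssim\lambda^2/R^2$, and the mass outside this ball is at most
\[
M-(1-\gamma)M_Q\le(\tfrac34-2\gamma)M_Q .
\]
Therefore $\int B(\zeta,\zeta)\rho\le|\zeta|^2(M-M_Q)+C_0\gamma+CR^{-2}$.

We apply Lemma \ref{locGN}(b) to $\tilde u$ with $\varrho=A\lambda$. Since $\lambda\norm\rho\lesssim1$, it gives
\begin{equation}\label{wGN}
2(1-\delta)\int B(\nabla\tilde u,\nabla\tilde u)\ge\frac1m\int\sqrt{\det B}\,\rho^2-CR^{-2},\qquad m=\tfrac34-\gamma .
\end{equation}
The remaining part $2\delta\int B(\nabla\tilde u,\nabla\tilde u)$ is at least $\delta\int b|\nabla u|^2-C_0\delta$. Pointwise,
\[
\frac{\sqrt{\det B}}m\rho^2+\tr B\,\big(\tfrac12n^2+n\rho\big)\ge b\big(1+\tfrac\beta2\big)(1-mk)n^2,\qquad k=\frac{2+\beta}{2\sqrt{1+\beta}}\le\frac2{\sqrt3},
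\]
and $B(v,v)-\frac12\tr B\,|v|^2\ge-\frac12b\beta|v|^2$. With $N=b^{1/2}|n|$, it remains to show that
\[
\big(1+\tfrac\beta2\big)(1-mk)N^2+\big(1-\tfrac12b\beta\big)|v|^2-(1+\delta)(1+\beta)b^{1/2}N|v|\gtrsim N^2+|v|^2 .
\]
Where $\beta\le\delta$, the left side is at least
\[
(\tfrac12N-|v|)^2+\gamma N^2-C_0\delta(N^2+|v|^2).
\]
Where $b\le\delta$, it is at least
\[
\big(1-\tfrac{\sqrt3}2\big)N^2+(1-\delta)|v|^2-6\delta^{1/2}N|v| .
\]
Both forms are positive definite for $\delta\ll\gamma$.
\end{proof}

\begin{lemma}[Virial inequality]\label{virial}
For all $R>0$ and $[t_1,t_2]\subset I$, with $\kappa$ as in \eqref{kappa},
\begin{equation}\label{vir}
c\int_{t_1}^{t_2}G_R\le\big(\kappa+C_0\gamma(1+|P|)+CR^{-2}\big)(t_2-t_1)+CR\big(G_R(t_1)+G_R(t_2)+1+|P|\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $\chi=\chi(y/R)$ be a smooth cutoff which equals one near $0$ and is supported where $b\le\eta^2$. Write
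\[
\Pi-P=\int\chi Bp+\Lambda,\qquad\Lambda=\int\big((1-\chi)B-I\big)p .
\]
The first integral is $O(\eta(G_R+1))$, and $|\dot X|\lesssim1$. We fix $\eta$ small. Then \eqref{dV} and Lemma \ref{coer} give, for every $|\zeta|\le1+\delta$,
\begin{equation}\label{dV2}
\dot V\le2H+|\zeta||P|+\tfrac18|\zeta|^2(M-M_Q)+C_0\gamma+CR^{-2}-\tfrac12c_1G_R+(\dot X-\zeta)\cdot\Lambda .
\end{equation}
The derivatives of the weight in $\Lambda$ are supported where $b\gtrsim1$. Also $\int b\rho^2\lesssim G_R+R^{-2}$, by \eqref{wGN} with $\zeta=0$. So \eqref{mom} and \eqref{sizes} yield
\begin{equation}\label{Lam}
|\dot\Lambda|\lesssim R^{-1}(G_R+1+R^{-2}),\qquad|\Lambda|\lesssim G_R+1+|P|,\qquad|\Lambda|\lesssim\lambda^{-2}.
\end{equation}

In \eqref{dV2} we choose $\zeta$ of length $1+\delta$ in the direction of $\Lambda$. The last term becomes
\[
e=\dot X\cdot\Lambda-(1+\delta)|\Lambda| .
\]
To integrate it, we cut $[t_1,t_2]$ from left to right into intervals $J=[t,t+Lr]$, where
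\[
r=C_1\big(|\Lambda(t)|+C_2R^{-2}\big)^{-1/2}.
\]
The last interval may be incomplete. There are finitely many intervals, since $\Lambda$ is bounded on $[t_1,t_2]$. The constants are chosen in this order:
\begin{itemize}
\item $C_1$ is such that $2\lambda^2|\Lambda|\le C_1^2$;
\item $\delta'\le\delta$ satisfies $\delta'C_1^2\le c_1/8$, and $L$ is given by Proposition \ref{drift};
\item $C_2$ is large, so that $|J|/R\le LC_1C_2^{-1/2}$ is small.
\end{itemize}
Let $o_J=\int_J|\dot\Lambda|$. Freezing $\Lambda$ at the left endpoint gives
\begin{equation}\label{freeze}
\int_Je\le\Big(\Big|\int_J\dot X\Big|-(1+\delta)|J|\Big)|\Lambda(t)|+C|J|o_J .
\end{equation}
We bound the first term on the right in three cases.
\begin{itemize}
\item If $J$ is the last interval, it is $\lesssim R|\Lambda(t_2)|+|J|o_J$.
\item If $|\Lambda(t)|\le C_2R^{-2}+2o_J$, it is $\lesssim C_2R^{-2}|J|+|J|o_J$.
\item Otherwise $|\Lambda|\ge\frac12(|\Lambda(t)|+C_2R^{-2})$ on $J$, so $\lambda\le r$ on $J$. By Proposition \ref{drift}, the term is at most $\delta'r^2|\Lambda(t)|\int_J\norm v^2\le\frac18c_1\int_JG_R$.
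\end{itemize}
By \eqref{Lam} and the choice of $C_2$, the multiples of $|J|o_J$ are at most $\int_J(\frac18c_1G_R+\gamma+R^{-2})$. Summing over $J$, we get
\[
\int_{t_1}^{t_2}e\le\int_{t_1}^{t_2}\big(\tfrac14c_1G_R+\gamma+CR^{-2}\big)+CR|\Lambda(t_2)| .
\]
Now integrate \eqref{dV2}, and bound the boundary terms by \eqref{V} and \eqref{Lam}.
\end{proof}

At a single scale, \eqref{vir} forces only exponential growth, at a rate $\simeq1/R$. We combine all scales by a point selection argument, in the spirit of the doubling lemma of \cite{PQS}.

\begin{lemma}[A priori bound]\label{apriori}
There are $N$ and $C_*$, depending only on $\gamma$ and $\lambda_0$, with the following property. If $R\le R_0:=(1+|H|+|P|)^{-1/2}$ and $[t-2NR,t+2NR]\subset I$, then
\[
\Phi(t,R):=R\int_{t-R}^{t+R}G_R\le C_* .
\]
\end{lemma}

\begin{proof}
Let $S(\tau)=\int_{t-\tau}^{t+\tau}G_R$. For $R\le\tau\le NR$, \eqref{vir} gives
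\[
S\le C_3(RS'+\tau R^{-2}),
\]
with $C_3$ independent of $N$. So $\Psi=S-C_3(\tau+C_3R)R^{-2}$ satisfies $\Psi\le C_3R\Psi'$.

Put $C_*=2C_3(1+C_3)$, and suppose that $\Phi(t,R)>C_*$. Then $\Psi(R)\ge S(R)/2$, and hence
\[
S(NR)\ge\tfrac12e^{(N-1)/C_3}S(R).
\]
Cut $[t-NR,t+NR]$ into $2N$ intervals of length $R$. Since $G_{R/2}\ge G_R$, the midpoint $t'$ of one of them satisfies
\[
\Phi(t',R/2)\ge\frac{e^{(N-1)/C_3}}{8N}\,\Phi(t,R)>C_*,
\]
provided the integer $N$ is large. We have $[t'-NR,t'+NR]\subset[t-2NR,t+2NR]$, so the step can be repeated. We obtain times $t_j$ in this compact interval with $\Phi(t_j,2^{-j}R)>C_*$ for all $j$. But $\Phi(t_j,2^{-j}R)\lesssim4^{-j}R^2\sup\norm n^2\to0$, where the supremum is taken over the same interval. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{T1}}
Suppose that $H<0$ and $T_+=\infty$. The solution is concentrated on $I=[0,\infty)$. Since $\norm\rho^2\ge2|H|$, the scale $\lambda$ is bounded. We take $\gamma$ small and then $R\ge1$ large, so that the error $C_0\gamma(1+|P|)+CR^{-2}$ in \eqref{vir} and \eqref{dV2} is less than $|H|$. In case (a) we also make it less than $|\kappa|/2$. From now on, constants may depend on the solution and on $R$.

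Since $G_R\le G_{R_0}$, Lemma \ref{apriori} gives
\begin{equation}\label{unit}
\sup_{t\ge0}\int_t^{t+1}G_R\le C .
\end{equation}
In particular, every unit interval contains a time with $G_R\le C$.

\medskip\textbf{(a)} Apply \eqref{vir} with $t_1=0$ and with such times $t_2\to\infty$. We get $0\le\frac12\kappa t_2+C$, which is impossible. Hence $T_+<\infty$.

\medskip\textbf{(b)} By \eqref{unit} and the first two bounds in \eqref{Lam}, $\Lambda$ is bounded on $[0,\infty)$. So \eqref{dV2} with $\zeta=0$ gives $\dot V\le H+C|\dot X|$. We integrate between two times with $G_R\le C$, one in $[t,t+1]$ and one in $[t+\tau-1,t+\tau]$. With \eqref{V} this yields
\[
|H|(\tau-2)\le C+C\int_t^{t+\tau}|\dot X| .
\]
Thus there is a fixed $\tau$ such that
\begin{equation}\label{moves}
\int_t^{t+\tau}|\dot X|\ge1\quad\text{for all }t\ge0 .
\end{equation}
On the other hand, $\int_t^{t+\tau}\norm v\le C$ by \eqref{unit}. By \eqref{X} we then have $\lambda\le C\lambda(t)$ on $[t,t+\tau]$, and $\int_t^{t+\tau}|\dot X|\le C\lambda(t)$. So $\lambda$ is bounded below, and the solution is bounded in $\mathcal H$ by \eqref{sizes}.

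\medskip\textbf{(c)} By uniqueness, $\rho(t)$ is invariant under the rotation, whose center we take to be the origin. The ball in \eqref{X} carries more than half of the mass, so it meets all of its rotated images. Some power of the rotation has an angle in $[\frac{2\pi}3,\frac{4\pi}3]$, and therefore $|X|\lesssim\lambda$. After enlarging $A$, \eqref{X} holds with $X\equiv0$. With this choice, \eqref{moves} is a contradiction. \qed

\begin{rem}\label{kfold}
Part (c) also holds for arbitrarily large masses, if the data are invariant under the rotation by $2\pi/k$ and $M<\frac34kM_Q$. Take $X\equiv0$ and $\zeta=0$. Each of the small balls in the proof of Lemma \ref{locGN}(b) has $k$ disjoint rotated copies, and so carries mass at most $M/k$. Hence \eqref{wGN} holds without removing a core, and $\dot V\le2H-c_1G_R+CR^{-2}$. The proofs of Lemma \ref{apriori} and of part (a) then apply.
\end{rem}

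\subsection{Proof of Theorem \ref{T2}}
By \eqref{energy} and \eqref{sizes}, $\norm{n(t)}\to\infty$ as $t\uparrow T$. Choose $K$ so large that every state with energy at most $H+1$ and $\norm n\ge K$ is concentrated, and that $\lambda\le1$ along solutions in this region. Choose $t_1\ge0$ with $\norm n\ge2K$ on $I=[t_1,T)$. We apply the preceding lemmas with $\lambda_0=1$. Since $\lambda\to0$ and $|\dot\lambda|\lesssim\lambda\norm v$, we have $\int_{t_1}^T\norm v=\infty$. Hence
\begin{equation}\label{div}
\int_{t_1}^T\norm v^2=\infty .
\end{equation}

\medskip\textbf{(a)} Only upper semicontinuity of $T_+$ has to be shown. Suppose that a sequence of data converges to the given data, and that the solutions $(u_j,n_j,v_j)$ exist on $[0,T+\tau]$ for some $\tau>0$.

We claim that $\norm{n_j}>K$ on $[t_1,T+\tau]$ for all large $j$. If not, let $s_j$ be the first time after $t_1$ with $\norm{n_j(s_j)}=K$, along a subsequence. Continuous dependence gives $\liminf s_j\ge T$. We apply \eqref{vir} to the $j$-th solution on $[t_1,s_j]$, with $R=1$. Since $G_1\lesssim\norm{n_j}^2$ at both endpoints, $\int_{t_1}^{s_j}\norm{v_j}^2$ is bounded uniformly in $j$. By Fatou's lemma this contradicts \eqref{div}, which proves the claim.

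So Lemma \ref{apriori} applies to the $j$-th solution at $t=T$, with a small $R$ independent of $j$. It gives $\int_{T-R}^T\norm{v_j}^2\le C_*/R$. This again contradicts \eqref{div}.

\medskip\textbf{(b)} The functions $X$ and $\lambda$ are Lipschitz on $I$, and $\lambda\to0$. So $X(t)$ has a limit $x_*$, and $|X(t)-x_*|+\lambda(t)\lesssim T-t$. By \eqref{X}, a ball of radius $C(T-t)$ around $x_*$ carries mass at least $(1-\gamma)M_Q$. This is more than $M/2$, so $x_*$ does not depend on $\gamma$. Now let $\gamma\to0$.

\medskip\textbf{(c)} For $t$ close to $T$, apply Lemma \ref{apriori} with $R=(T-t)/(4N)$. It gives
\[
\int_{t-R}^{t+R}\norm v^2\le\frac{C_*}R,\qquad\int_{t-R}^{t+R}\norm v\le\sqrt{2C_*}.
\]
We sum these bounds over intervals whose lengths decrease geometrically. The first gives the stated estimate for $\int\norm v^2$. The second gives
\[
\int_{t_1}^t\norm v\le C(\gamma)\log\frac1{T-t}+O(1).
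\]
Since $|\dot\lambda|\lesssim\lambda\norm v$, we obtain $\lambda(t)^{-1}=O((T-t)^{-q})$ with $q$ depending only on $\gamma$. Together with \eqref{sizes} this finishes the proof. \qed

\appendix
\section{}
The following localizations of \eqref{GN} were used in Lemmas \ref{core} and \ref{coer}.

\begin{lemma}[Localized Gagliardo--Nirenberg inequalities]\label{locGN}
Let $\varepsilon>0$, and let $f\in H^1(\R^2)$ with $\norm f^2\le2M_Q$.
\begin{enumerate}
\item[(a)] If $\int_{B(z,L)}|f|^2\le mM_Q$ for all $z\in\R^2$, where $m\le2$, then
\[
\int|f|^4\le2m(1+\varepsilon)\norm{\nabla f}^2+C_\varepsilon L^{-2}.
\]
\item[(b)] Let $B$ be the matrix field of Section \ref{S3}. If $\int_{|y|>\varrho}|f|^2\le mM_Q$, where $m\le2$, then
\[
\int\sqrt{\det B}\,|f|^4\le2m(1+\varepsilon)\int B(\nabla f,\nabla f)+C_\varepsilon R^{-2}\Big(1+\varrho^2\int|f|^4\Big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
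Let $0<\eta\ll\varepsilon$. Choose $\chi\in C_c^\infty(B(0,1))$ with $0\le\chi\le1$ and $\int\chi^2\le(1+\eta)\int\chi^4$. Let $B_0$ be a constant positive definite matrix and $g$ a real cutoff. After a linear change of variables, \eqref{GN} gives
\begin{equation}\label{A1}
\sqrt{\det B_0}\int g^4|f|^4\le\frac{2\norm{gf}^2}{M_Q}\int(1+\eta)g^2B_0(\nabla f,\nabla f)+C_\eta|B_0||\nabla g|^2|f|^2 .
\end{equation}
For (a), take $B_0=I$ and $g=\chi((\cdot-z)/L)$, and integrate over $z$.

For (b), let $|z|\ge2\varrho$, and take $B_0=B(z)$ and $g=g_z=\chi((\cdot-z)/(\eta|z|))$. Then $\norm{g_zf}^2\le mM_Q$. Since $b\le B\le3b$ and $|\nabla B|\lesssim b/|y|$, on the support of $g_z$ we have
\[
(1-C\eta)B\le B(z)\le(1+C\eta)B,\qquad|B(z)||\nabla g_z|^2\le C_\eta R^{-2}.
\]
For $y\ne0$, the map $z\mapsto(y-z)/(\eta|z|)$ is a diffeomorphism on $B(y,2\eta|y|)$, with Jacobian $(1+O(\eta))(\eta|z|)^{-2}$. Hence
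\[
\int g_z(y)^k\,\frac{dz}{(\eta|z|)^2}=(1+O(\eta))\int\chi^k,\qquad k=2,4 .
\]
If $|y|\ge4\varrho$, only points with $|z|\ge2\varrho$ contribute. So integrating \eqref{A1} against $(\eta|z|)^{-2}dz$ over $|z|\ge2\varrho$ proves the claim for the part of the integral with $|y|\ge4\varrho$. On the remaining ball, $\sqrt{\det B}\lesssim\varrho^2R^{-2}$.
\end{proof}

\end{document}
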